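\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\sE}{\mathsf E}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\bC}{\overline C}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Classification of link maps]{Classification of link maps and completeness of higher order Kirk invariants}
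\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify link maps of $n$ two-spheres in the four-sphere up to link-homotopy, for every $n$. The complete invariant is a class in the fourth homology group of a space built from the reduced free group, taken up to basis-conjugating automorphisms. The higher order Kirk invariants of Audoux, Meilhan and Yasuhara factor through this group, and we identify their kernel and cokernel with homology groups of a finite chain complex. It follows that these invariants, taken up to change of basing, are complete if and only if $n\le 3$. Their kernel is $(\Z/2)^3$ for $n=4$, and is infinite for $n\ge5$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{link map}, in this paper, is a continuous map from $n$ ordered, oriented $2$-spheres to $S^4$ that sends distinct spheres to disjoint sets. Two link maps are \emph{link-homotopic} if they are joined by a path of link maps. This relation goes back to Milnor's work on classical links \cite{Milnor}.

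Fenn and Rolfsen found the first nontrivial link map \cite{FR}. Kirk then introduced a pair of polynomial invariants of $2$-component link maps and determined their image \cite{Kirk}, and Schneiderman and Teichner proved that they are complete \cite{ST}. For any $n$, Bartels and Teichner showed that embedded link maps are link-homotopically trivial \cite{BT}.

Kirk's invariant was extended to more components by Stirling \cite{Stirling} and by Audoux, Meilhan and Yasuhara \cite{AMY}. Once a meridian is chosen for each component, the double points of the $i$th component define an element $S_i(L)$ in the group ring of a reduced free group. The main theorems of \cite{AMY} state that these \emph{higher order Kirk invariants} are invariants of based link maps, and derive from them invariants that do not depend on the basing. For $n=3$, Stirling described the effect of all basing changes, and the resulting invariant is singled out in \cite{AMY} as a candidate for a complete one. More recently, Mar\v ci\v c defined invariants from quandle weights of double points \cite{Marcic}, and Jab\l onowski showed that, for spheres, they are determined by the $S_i$ \cite{Jab}. See also \cite{Audoux} for work on $2$-string links. To our knowledge, no classification was known for any $n\geq3$.
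\medskip

The purpose of this paper is to give a classification for all $n$, and to measure exactly what the higher order Kirk invariants miss.

We construct a $3$-connected space $\cX$ from the reduced free group, and associate with a based link map a map $S^4\to\cX$. The resulting class in $H_4(\cX)$ is a complete invariant up to basing change, and every class is realized (Theorem \ref{th:class}). The $S_i$ are read from this class by taking cup squares, and they fit in a four-term exact sequence that generalizes the one of Kirk, Schneiderman and Teichner (Theorem \ref{th:exact}). Computing its terms (Theorem \ref{th:values}), we find that the $S_i$, and hence Stirling's invariant, classify $3$-component link maps, and that they fail to classify link maps with four or more components (Corollary \ref{cor:main}). For $n=2$, we obtain a proof of the theorem of \cite{ST} that does not use Freedman's disk embedding theorem.

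Our approach owes much to \cite{BT}. We rely on the theorem proved there that link concordance implies link-homotopy, and we borrow the strategy of building a singular concordance out of a bordism over a nilpotent group, by means of Casson's finger moves \cite{Casson}. The space $\cX$ is in the spirit of Orr's spaces \cite{Orr} and of the rack space of Fenn, Rourke and Sanderson \cite{FRS}. The passage from a nilpotent group to the Koszul complex of its Lie ring is modeled on work of Igusa and Orr \cite{IO}.

The results are stated in Section \ref{sec:def}. Sections \ref{sec:col} and \ref{sec:class} contain the topological arguments, and Sections \ref{sec:exact} and \ref{sec:comp} the algebraic ones.

\section{Definition of the invariant and main results}\label{sec:def}

We fix $n\ge2$. Homology has integer coefficients unless otherwise stated. We write $M_Q$ for the coinvariants of a $Q$-module $M$, and $\ext^k$, $S^k$, $\Gamma^k$ for exterior, symmetric and divided powers.

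\subsection{Reduced free groups}

If a group is normally generated by $m_1,\dots,m_n$, its \emph{reduced group} is the largest quotient in which each $m_i$ commutes with all its conjugates. Let $G=\mathrm RF_n$ be the reduced free group on $x_1,\dots,x_n$, let $N_i$ be the normal closure of $x_i$, and set
\[ Q_i=G/N_i\cong \mathrm RF_{n-1},\qquad P_i=\Z Q_i. \]
Let $\Lambda_i$ be the ring of polynomials in non-commuting variables $X_j$, $j\neq i$, modulo monomials with a repeated variable. The \emph{reduced Magnus expansion} is the ring map $E_i:P_i\to\Lambda_i$ given by $x_j\mapsto1+X_j$. We set $J_i=\ker E_i$. We shall use the following standard facts, see \cite{Milnor,HL,Darne}.

\begin{enumerate}
\item[(R1)] We have $G=N_i\rtimes Q_i$, with $N_i$ abelian. The map $q\mapsto qx_iq^{-1}$ extends to a surjection of $Q_i$-modules $\partial_i:P_i\to N_i$ with kernel $J_i$, so that $N_i\cong\Lambda_i$. Moreover $E_i$ is injective on $Q_i$. Hence $\partial_i$ maps $Q_i$ bijectively onto the conjugacy class of $x_i$, and the centralizer of $x_i$ is $N_i$.
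\item[(R2)] The group $G$ is torsion-free nilpotent. The Lie ring $\fg=\fg_n$ of its lower central series is the free Lie ring on $\xi_1,\dots,\xi_n$, modulo brackets with a repeated generator. It is $\N^n$-graded and free abelian. For each $i$ we have $\fg=\Lambda_i\rtimes\fq_i$, where $\fq_i\cong\fg_{n-1}$, the generator $\xi_i$ is $1\in\Lambda_i$, and $\xi_j$ acts by left multiplication by $X_j$.
\end{enumerate}

We denote by $\cA_n$ the group of automorphisms of $G$ that send each $x_i$ to a conjugate of itself.

\subsection{Colorings and higher order Kirk invariants}

In what follows, $W$ is one of $S^3$, $S^4$, $S^3\times I$ and $S^4\times I$, and $m=\dim W$.

\begin{defi}
A \emph{generalized link map} in $W$ is a proper smooth map in general position $f=\bigsqcup f_i:\bigsqcup_{i=1}^nV_i\to W$, where the $V_i$ are compact oriented $(m-2)$-manifolds with disjoint images. The $V_i$ may be empty or disconnected. A \emph{coloring} of $f$ is a homomorphism $\rho$ from the fundamental group of its complement to $G$, considered up to conjugation, that sends every meridian of $V_i$ to a conjugate of $x_i$. A colored generalized link map in $S^k\times I$ is a \emph{cobordism} between its two ends.
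\end{defi}

Let $L$ be a link map in general position. A \emph{basing} of $L$ is a choice of one meridian for each component. It identifies the reduced group of the complement with $G$ (see \cite[Lem.~2.4]{AMY}, where this is attributed to Krushkal), and thus induces a coloring $\rho$. We shall see in Lemma \ref{lem:moves} that all colorings of $L$ arise in this way, and that any two differ by an element of $\cA_n$.

A double point $p$ of the $i$th component has a sign $\varepsilon(p)$. It also has a double point loop, which we base using the whisker of the $i$th meridian. This loop gives an element $g_p\in Q_i$, defined up to inversion. The equivariant self-intersection of the $i$th component is
\[ \sigma_i(L,\rho)=\sum_p\varepsilon(p)\,(g_p+g_p^{-1}-2)\in\Z Q_i. \]
The invariant of \cite{AMY} is $S_i(L)=\sum_p\varepsilon(p)(g_p-1)$, where $g_p$ is chosen positive for a certain order on $Q_i$. So $S_i$ and $\sigma_i$ determine each other, and all the numerical invariants of \cite{AMY} are functions of $\sigma_i$. Denoting by $s\mapsto\bar s$ the involution of $\Z Q_i$ induced by inversion, we set
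\[ \Sigma_i=\{s\in\Z Q_i\mid \bar s=s,\ E_i(s)=0\}. \]

\subsection{The space \texorpdfstring{$\cX$}{X} and the invariant \texorpdfstring{$\Theta$}{Theta}}\label{sec:space}

Let $G$ act on $P_i$ through $Q_i$. Then $\partial_i:P_i\to G$ is a crossed module, and we let $\cX_i$ be its classifying space \cite{BH}. It contains $\cB=BG$ as a subcomplex. Let $\cT_i$ be the classifying space of the crossed module $P_i\to Q_i$ with trivial boundary map. This is the bundle over $BQ_i$ with fiber $K(P_i,2)$, and it contains $BQ_i$ as its zero section. We need the following properties.

\begin{enumerate}
\item[(X1)] We have $\pi_1\cX_i=Q_i$ and $\pi_2(\cX_i,\cB)=P_i$, with boundary map $\partial_i$. Moreover $\pi_2\cX_i=J_i$, and $\pi_k\cX_i=0$ for $k\geq3$.
\item[(X2)] The natural map $\cX_i\to\cT_i$ is a fibration with fiber the torus $BN_i$, and $\cB$ is the preimage of $BQ_i$. Over the fiber $K(P_i,2)$, it is the principal $BN_i$-bundle with Chern class $\pm\partial_i$.
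\end{enumerate}
Since $\partial_i:P_i\to N_i$ has a $\Z$-linear section, the inclusion $BN_i\to\cX_i$ is null-homotopic. We denote by $u_i\in H^2(\cX_i,\cB;P_i)$ the pullback of the fundamental class of $(\cT_i,BQ_i)$.

\begin{defi}
The space $\cX$ is the union of $\cX_1,\dots,\cX_n$ along $\cB$, and $\cL_n=H_4(\cX)$.
\end{defi}

Let $\alpha\in\cA_n$, and write $\alpha(x_i)=g_ix_ig_i^{-1}$ with $g_i\in Q_i$. Together with the map $q\mapsto\alpha(q)g_i$ on $P_i$, it is an automorphism of the $i$th crossed module. Hence $\cA_n$ acts on $\cX$ and on $\cL_n$.

Given a generalized link map $f$, let $\nu_i$ be disjoint regular neighborhoods of the $f_i(V_i)$. The \emph{exterior} of $f$ is the closure of the complement of their union.

\begin{defi}
A map $\phi:W\to\cX$ is \emph{adapted} to $f$ if it sends the exterior to $\cB$ and each $\nu_i$ to $\cX_i$, and if every meridian disk of $V_i$ represents an element of the subset $Q_i\subset P_i=\pi_2(\cX_i,\cB)$.
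\end{defi}

An adapted map induces a coloring. Conversely, every coloring is induced by an adapted map, which is unique up to homotopy (Lemma \ref{lem:adapted}). For a colored link map $(L,\rho)$ with adapted map $\phi$, we set
\[ \Theta(L,\rho)=\phi_*[S^4]\in\cL_n. \]
By construction, $\Theta(L,\alpha\rho)=\alpha\cdot\Theta(L,\rho)$ for $\alpha\in\cA_n$.

\begin{theo}\label{th:class}
Every element of $\cL_n$ is of the form $\Theta(L,\rho)$. Two link maps $L$ and $L'$ are link-homotopic if and only if $\Theta(L,\rho)=\Theta(L',\rho')$ for some colorings $\rho$ and $\rho'$. Thus $\Theta$ induces a bijection from the set of link-homotopy classes of $n$-component link maps to $\cL_n/\cA_n$.
\end{theo}

The proof is given in Section \ref{sec:class}.

\subsection{Comparison with the higher order Kirk invariants}

We identify $(P_i\otimes P_i)_{Q_i}$ with $\Z Q_i$ by $g\otimes h\mapsto g^{-1}h$. Evaluating $u_i\cup u_i$ gives a map $H_4(\cX_i,\cB)\to\Z Q_i$, which we denote by $\sigma_i$. We use the same notation for its composite with
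\[ \cL_n\to H_4(\cX,\cB)=\bigoplus\nolimits_jH_4(\cX_j,\cB)\to H_4(\cX_i,\cB), \]
and we set $\sigma=(\sigma_1,\dots,\sigma_n)$. Note that $\sigma_i(\alpha\cdot\theta)=g_i^{-1}\alpha(\sigma_i(\theta))g_i$, so that $\cA_n$ preserves $\ker\sigma$.

In Section \ref{sec:small} we construct a finite chain complex $\bC_n$. As a group, it is the part of $\ext\fg_n$ of degree at most $2$ in each generator.

\begin{theo}\label{th:exact}
We have $\sigma_i(\Theta(L,\rho))=\sigma_i(L,\rho)$, and there is an exact sequence
\[ 0\longrightarrow H_4(\bC_n)\longrightarrow\cL_n\stackrel{\sigma}{\longrightarrow}\bigoplus_{i=1}^n\Sigma_i\longrightarrow H_3(\bC_n)\longrightarrow0. \]
\end{theo}

\begin{theo}\label{th:values}
The group $H_4(\bC_n)$ is trivial for $n\le3$, is isomorphic to $(\Z/2)^3$ for $n=4$, and has rank at least $10$ for $n\geq5$. Moreover $H_3(\bC_2)\cong\Z$ and $H_3(\bC_3)\cong\Z^7\oplus(\Z/2)^2$.
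\end{theo}

These two theorems are proved in Sections \ref{sec:exact} and \ref{sec:comp}. They have the following consequence.

\begin{cor}\label{cor:main}\leavevmode
\begin{enumerate}
\item For $n\le3$, two link maps are link-homotopic if and only if they admit basings for which all the $S_i$ agree. In particular, $L$ is link-homotopically trivial if and only if $S_i(L)=0$ for all $i$.
\item For $n=4$, there is a link-homotopically nontrivial link map with $S_i=0$ for all $i$. At most eight link-homotopy classes realize any given value of $(S_1,\dots,S_4)$.
\item For $n\geq5$, there are infinitely many link-homotopy classes with $S_i=0$ for all $i$.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (1) and (2) are immediate from the three theorems, since the trivial link has $\Theta=0$ and $\{0\}$ is an orbit of $\cA_n$. For (3), take $\theta\in\ker\sigma$ of infinite order. Its positive multiples have distinct divisibilities in the finitely generated group $\ker\sigma$ modulo torsion, so they lie in distinct orbits.
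\end{proof}

\section{Colored cobordism}\label{sec:col}

\subsection{Moves on colored link maps}

\begin{lemma}\label{lem:trace}
A coloring of a generalized link map in $S^3$ or $S^4$ extends over the trace of any generic link-homotopy.
\end{lemma}

\begin{proof}
Such a homotopy is a sequence of isotopies and of local moves that involve a single $V_i$. These are crossing changes in $S^3$, and finger, Whitney and cusp moves in $S^4$ \cite[Ch.~1]{FQ}. For each move, the group of the complement of the trace is obtained from that of the initial complement by adding at most one relation, which says that two meridians of $V_i$ commute. This relation holds in $G$.
\end{proof}

\begin{lemma}\label{lem:moves}
Let $(f,\rho)$ be a colored generalized link map in $W$.
\begin{enumerate}
\item One can make all the $V_i$ nonempty and connected by a modification in the interior of $W$. If $W$ is closed, this is a cobordism.
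\item If all the $V_i$ are nonempty and connected, then $\rho$ induces an isomorphism from the reduced group of the complement to $G$, and there are meridians $m_i$ of $V_i$ with $\rho(m_i)=x_i$.
\item If moreover $m\geq4$, then after finitely many finger moves, each between two sheets of the same $V_i$, the map
\[ f_i:V_i\longrightarrow W_i:=W\setminus\bigcup\nolimits_{j\neq i}f_j(V_j) \]
is trivial on $\pi_1$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) First add a small trivial link colored by $x_1,\dots,x_n$, so that $\rho$ is onto. Any two components of $V_i$ can then be joined by an arc along which their meridians have the same color. Tubing along this arc (a band sum if $m=3$) has a trace whose complement has, as only new relation, the equality of these two meridians. So the coloring extends.

(2) Since $W$ is simply connected, the group $\pi$ of the complement is normally generated by one meridian for each $i$. Its reduced group $\mathrm R\pi$ is a product of $n$ abelian normal subgroups, hence is nilpotent. In a nilpotent group, normal generators are generators. So $\rho$ is onto, and we can choose the $m_i$ with $\rho(m_i)=x_i$. Then $x_i\mapsto m_i$ defines a surjection $G\to\mathrm R\pi$ that is a section of $\rho$.

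(3) As $\pi$ is finitely generated and $G$ is finitely presented, $\ker\rho$ is normally generated by finitely many commutators $[m_i,m_i^g]$. A finger move along an arc representing $g$ adds exactly the relation $[m_i,m_i^g]=1$ to $\pi$. This is Casson's observation for $m=4$ \cite{Casson}, and the local model for $m=5$ is obtained by spinning, see also \cite{BT}. So we may assume that $\rho$ is an isomorphism, and then $\pi_1W_i=G/N_i$. A generic loop in $V_i$ has a push-off that commutes with a meridian of $V_i$. By (R1), this push-off lies in $N_i$.
\end{proof}

\subsection{Adapted maps}

\begin{lemma}\label{lem:adapted}
Every coloring is induced by an adapted map $\phi$, which is unique up to homotopy. The class $\phi^*u_i$ is Poincar\'e dual to a lift $\tilde f_i$ of $f_i$ to the $Q_i$-cover of $\nu_i$.
\end{lemma}

\begin{proof}
The coloring gives a map from the exterior to $\cB$, unique up to homotopy. The neighborhood $\nu_i$ is obtained from its frontier by attaching the cells dual to the simplices of $f_i(V_i)$. These have dimension at least $2$, and the $2$-cells are meridian disks. Hence the $Q_i$-cover of the exterior extends uniquely over $\nu_i$.

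By (R1), near a regular point of $f_i(V_i)$ there is exactly one sheet of this cover in which the meridian has color $x_i$. This defines a lift $\tilde f_i$ on the regular part of $V_i$. It extends to $V_i$, because the singular set has codimension at least $2$. Intersection with $\tilde f_i$ is a relative $P_i$-valued $2$-cocycle $c$. On a based meridian disk whose boundary has color $qx_iq^{-1}$, with $q\in Q_i$, it takes the value $q$.

An adapted map must send each $2$-cell to the element of $\pi_2(\cX_i,\cB)$ prescribed by $c$. The obstruction to extending over a $3$-cell lies in $\pi_2\cX_i\subset P_i$, and is the value of the coboundary of $c$, which is zero. All further obstructions to existence and uniqueness vanish by (X1).
\end{proof}

\begin{lemma}\label{lem:transverse}
Let $\phi:W\to\cX$ be a map whose restriction to $\partial W$ is adapted to a colored generalized link map $f'$. Then $f'$ is the boundary of a colored generalized link map $f$ in $W$, and $\phi$ is homotopic to a map adapted to $f$.
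\end{lemma}

\begin{proof}
Let $\nu'_i\subset\partial W$ be the neighborhoods associated with $f'$. Up to homotopy, $\cX$ is obtained by joining each $\cX_i$ to $\cB$ by a cylinder $\cB\times I$. By transversality to the middles of these cylinders, we may assume that there are disjoint compact codimension $0$ submanifolds $U_i\subset W$ such that $U_i\cap\partial W=\nu_i'$, that $\phi(U_i)\subset\cX_i$, and that the closure of the rest of $W$ is sent to $\cB$. Let $A_i$ be the frontier of $U_i$, and let tildes denote the induced $Q_i$-covers.

The class $\phi^*u_i\in H^2(U_i,A_i;P_i)$ is dual to a class in $H_{m-2}(\widetilde U_i,\tilde\nu_i')$, whose boundary is the class of $\tilde f'_i$. Oriented bordism agrees with homology in dimensions at most $3$. So this class is represented by a map $\tilde f_i:V_i\to\widetilde U_i$ that extends $\tilde f_i'$. We may assume that its projection $f_i$ is proper, generic and disjoint from $A_i$. Let $\nu_i\subset U_i$ be a regular neighborhood of its image that extends $\nu'_i$. Then $\phi^*u_i$ is the image of the class
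\[ u'\in H^2\big(U_i,\overline{U_i\setminus\nu_i};P_i\big) \]
dual to $\tilde f_i$.

Maps of pairs to $(\cT_i,BQ_i)$ that cover a given map to $BQ_i$ are classified by relative twisted $H^2$. Hence the composite $U_i\to\cX_i\to\cT_i$ is homotopic, rel.\ $A_i$, to a map that sends $\overline{U_i\setminus\nu_i}$ to $BQ_i$ and has class $u'$. Lift this homotopy using (X2). The resulting map is adapted to $f$, since $u'$ takes a value in $Q_i$ on each meridian disk. It agrees with $\phi$ on the exterior of $f'$ in $\partial W$.
\end{proof}

By van Kampen's theorem, $\pi_1\cX=G/N_1\cdots N_n$ is trivial. The last two lemmas therefore give the following.

\begin{prop}\label{prop:PT}
For $k=3,4$, adapted maps induce a bijection from the set of cobordism classes of colored generalized link maps in $S^k$ to $\pi_k\cX$.
\end{prop}

\begin{prop}\label{prop:conn}
The space $\cX$ is $3$-connected. In particular, $\pi_4\cX=\cL_n$.
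\end{prop}

\begin{proof}
The boundary map from $H_2(\cX,\cB)=\bigoplus(P_i)_{Q_i}=\Z^n$ to $H_1(G)$ is an isomorphism, so $H_2(G)\to H_2(\cX)$ is onto. By Hopf's formula, $H_2(G)$ is generated by the tori associated with the relators $[x_i,x_i^g]$. These lie in $BN_i$, which is null-homotopic in $\cX$. Hence $\pi_2\cX=0$.

By Proposition \ref{prop:PT} and Lemma \ref{lem:moves}, an element of $\pi_3\cX$ is represented by a colored $n$-component link in $S^3$ whose reduced group is isomorphic to $G$, with meridians sent to the generators. Such a link is link-homotopic to the trivial link \cite[Thm.~8]{Milnor}, and this gives a cobordism by Lemma \ref{lem:trace}. Any coloring of the trivial link extends over the standard disks that it bounds. Hence $\pi_3\cX=0$.
\end{proof}

\section{Proof of the classification theorem}\label{sec:class}

A \emph{link concordance} is a continuous map $\bigsqcup S^2\times I\to S^4\times I$ that sends distinct components to disjoint sets, and for which the preimage of $S^4\times\{t\}$ is $\bigsqcup S^2\times\{t\}$ when $t=0,1$. We use the following result; see \cite{BPT} for its extension to all dimensions.

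\begin{theo}[{\cite[Thm.~5]{BT}}]\label{th:BT}
The two ends of a link concordance are link-homotopic.
\end{theo}

\begin{proof}[Proof of Theorem \ref{th:class}]
\emph{Invariance.} A link-homotopy from $L$ to $L'$ can be made generic, and any coloring of $L$ extends over its trace by Lemma \ref{lem:trace}. The two ends then have the same $\Theta$. By Lemma \ref{lem:moves}(2), the orbit of $\Theta(L,\rho)$ under $\cA_n$ does not depend on $\rho$.

\emph{Realization.} By Propositions \ref{prop:PT} and \ref{prop:conn}, any element of $\cL_n$ is represented by a colored generalized link map $f$ in $S^4$. By Lemma \ref{lem:moves}, we may assume that the surfaces $V_i$ are connected and that $f_1:V_1\to W_1$ is trivial on $\pi_1$. Then $f_1$ factors, up to homotopy in $W_1$, through a degree one map $V_1\to S^2$. So it is homotopic in $W_1$ to an immersed sphere with small unknotted handles attached. This link-homotopy is a cobordism by Lemma \ref{lem:trace}. The removal of the handles is also a cobordism, as it does not change the group of the complement. We then apply Lemma \ref{lem:moves}(3) again and treat $V_2$ in the same way, and so on. The components already treated remain spheres, so we end with a colored link map.

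\emph{Completeness.} Suppose that $\Theta(L,\rho)=\Theta(L',\rho')$. By Propositions \ref{prop:PT} and \ref{prop:conn}, there is a cobordism $f$ from $(L,\rho)$ to $(L',\rho')$ in $W=S^4\times I$. By Lemma \ref{lem:moves}, we may assume that each $3$-manifold $V_i$ is connected and that $f_i:V_i\to W_i$ is trivial on $\pi_1$.

Attach finitely many $2$-cells to $V_i$ to obtain a simply connected complex $V_i^+$, and extend $f_i$ to a map $V_i^+\to W_i$. Since $\dim W=5$, general position makes the new $2$-cells of distinct indices disjoint. The images of the $V_i^+$ are then pairwise disjoint. The two boundary spheres of $V_i$ are homologous, hence homotopic in $V_i^+$ by the Hurewicz theorem. Mapping these homotopies to $W$ and adding collars, we obtain a link concordance from $L$ to $L'$. We conclude by Theorem \ref{th:BT}.
\end{proof}

\section{Kernel and cokernel of the higher order Kirk invariants}\label{sec:exact}

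This section is devoted to the proof of Theorem \ref{th:exact}.

\subsection{A finite filtered complex}\label{sec:small}

We call a free abelian group \emph{weighted} if it has a basis whose elements carry weights in $\N^n$. Weights are ordered componentwise. We denote by $F^d$ the span of the basis elements of weight at least $d$, and by $F_i^w$ the span of those whose $i$th weight is at least $w$. A map is \emph{filtered} if it preserves every $F^d$. We write $\gr_d$ for the graded piece of weight $d$.

Choose a basis $\beta_1,\dots,\beta_r$ of $\fg$ made of iterated brackets of generators, listed by nondecreasing length. Let $b_k\in G$ be the corresponding commutators, and $d(b_k)\in\N^n$ their degrees. Every element of $G$ is uniquely a product $b_1^{a_1}\cdots b_r^{a_r}$. The ring $\Z[t^{\pm1}]$ has the basis $e_s(t)=(t-1)^st^{-\lfloor s/2\rfloor}$, $s\geq0$, and the $e_s$ with $s\geq w$ span the ideal generated by $(t-1)^w$. So $R=\Z G$ has the basis $\prod_ke_{s_k}(b_k)$, to which we give the weight $\sum s_kd(b_k)$.

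Consider the ring map from $R$ to the completed enveloping algebra of $\fg\otimes\Q$ given by $x_i\mapsto\exp\xi_i$. It sends the above basis element to the Poincar\'e--Birkhoff--Witt monomial $\prod\beta_k^{s_k}$, plus terms of strictly greater degree. Hence $F^dR$ is the preimage of the part of degree at least $d$. It follows that
\[ F^dR\cdot F^{d'}R\subset F^{d+d'}R,\qquad \gr R=U(\fg),\qquad F_i^wR=I_i^w, \]
where $I_i$ is the kernel of $R\to\Z Q_i$.

\begin{lemma}\label{lem:res}
There is an $R$-linear filtered differential on $\sE=R\otimes\ext\fg$ that makes it a free resolution of $\Z$. For every upward closed set of weights, the corresponding subcomplex of the augmented complex is acyclic.
\end{lemma}

\begin{proof}
We use a construction of the type introduced by Shamash \cite{Shamash}. Let $G_k$ be the quotient of $G$ by $b_{k+1},\dots,b_r$. Its group ring is weighted by the basis elements that involve only $b_1,\dots,b_k$. We build a resolution for $G_k$ by induction, starting with $\Z$ for $k=0$.

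Let $\sE'$ be the resolution for $G_{k-1}$, and set $b=b_k$, $\beta=\beta_k$. The element $b-1$ is central in $\Z G_k$, and multiplication by it is a bijection onto the kernel of $\Z G_k\to\Z G_{k-1}$. This bijection raises weights by at least $d(b)$, and its inverse lowers them by at most $d(b)$. Lift the matrix entries of the differential of $\sE'$ to $\Z G_k$, using the inclusion of bases. This gives a filtered endomorphism $\delta$ of a free $\Z G_k$-module $\widetilde\sE$. We have $\delta^2=(b-1)\theta$ for a unique $\theta$, which commutes with $\delta$. On $\sE=\widetilde\sE\oplus\beta\widetilde\sE$, set
\[ \partial(u+\beta v)=\delta u+(b-1)v-\beta(\delta v+\theta u). \]
Then $\partial$ is filtered and $\partial^2=0$. The projection $\sE\to\sE'$ is a chain map that sends each basis element to a basis element of the same weight, or to zero. Its kernel $(b-1)\widetilde\sE\oplus\beta\widetilde\sE$ has the filtered contraction $(b-1)u+\beta v\mapsto\beta u$. The lemma follows.
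\end{proof}

Let $C=\Z\otimes_R\sE$. This is a finite weighted complex with homology $H_*(G)$. By Lemma \ref{lem:res}, $\gr\sE$ is a free resolution of $\Z$ over $U(\fg)$. Hence
\begin{equation}\label{eq:gr}
H_*(\gr_dC)=H_*(\fg)_d,
\end{equation}
the part of degree $d$ of the Lie homology of $\fg$. We define
\[ D_i=F_i^3C,\qquad \bC_n=C\big/(D_1+\dots+D_n). \]

By (R2), the Koszul complex $\ext\fg$ splits according to the $i$th degree. If $d'$ is $d$ with its $i$th entry removed, this gives
\begin{equation}\label{eq:split}
H_k(\fg)_d=H_{k-d_i}\big(\fq_i;\ext^{d_i}\Lambda_i\big)_{d'}.
\end{equation}

\begin{lemma}\label{lem:vanish}
If two entries of $d$ are at least $w\geq1$, then $H_k(\fg)_d=0$ for $k\le w$.
\end{lemma}

\begin{proof}
Say $d_i,d_j\geq w$. By \eqref{eq:split}, only the case $k=w=d_i$ needs an argument. As the module $\Lambda_i$ is generated by $1$, the coinvariants of $\ext^w\Lambda_i$ are spanned by elements $1\wedge a_2\wedge\dots\wedge a_w$. These have degree at most $w-1$ in $X_j$.
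\end{proof}

\begin{lemma}\label{lem:cone}
For $k\le4$, the group $H_k(\bC_n)$ is the $k$th homology of the mapping cone of $\bigoplus D_i\to C$.
\end{lemma}

\begin{proof}
The kernel of $\bigoplus D_i\to\sum D_i$ has a finite filtration whose quotients are sums of complexes $\gr_dC$, where two entries of $d$ are at least $3$. By Lemma \ref{lem:vanish}, it has no homology in degrees at most $3$. Now apply the five lemma.
\end{proof}

We next describe $D_i$ topologically. View $\cB$ as a torus bundle over $BQ_i$, where $BQ_i$ has a single vertex. Up to homotopy, $\cB$ has a cell structure whose cells are products of cells of $BQ_i$ with standard cells of the torus. Its cellular chain complex is
\[ C^i=\bigoplus\nolimits_{p,q}C_p(BQ_i)\otimes\ext^qN_i. \]

\begin{lemma}\label{lem:wall}
There is a homotopy equivalence $C\simeq C^i$ that induces the identity of $H_*(G)$, and restricts to a homotopy equivalence from $D_i$ to the subcomplex $\{q\geq3\}$.
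\end{lemma}

\begin{proof}
The cellular chain complex of the universal cover is Wall's resolution \cite{Wall}. Its differential is the Koszul differential of $N_i$, whose entries lie in $I_i$, plus terms that lower $p$ by some $s\geq1$ and raise $q$ by $s-1$. So the differential preserves the submodules
\[ F^w=\bigoplus\nolimits_{p,q} I_i^{\max(w-q,0)}\otimes C_p(BQ_i)\otimes\ext^qN_i. \]
For $w\geq1$, the complex $F^w$ is acyclic. Indeed, filtering by $p$ reduces this to the same statement for the Koszul resolution of the free abelian group $N_i$, which is given by the proof of Lemma \ref{lem:res}. The complexes $F_i^w\sE$, $w\geq 1$, are also acyclic. The usual comparison of free resolutions, carried out on generators, then gives chain maps and homotopies between the two resolutions that preserve these filtrations. Apply $\Z\otimes_R-$.
\end{proof}

\subsection{The homology of the pair \texorpdfstring{$(\cX_i,\cB)$}{(Xi,B)}}

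In this subsection we fix $i$, and drop it from $N$, $P$, $Q$ and $J$. Let $\cB_i'\subset\cB$ be the part lying over the $1$-skeleton of $BQ$. Fix a null-homotopy of $BN$ in $\cX_i$, that is, a map from $\mathrm{Cone}(BN)$ to $\cX_i$.

\begin{lemma}\label{lem:rel}\leavevmode
\begin{enumerate}
\item There is an exact sequence
\[ 0\longrightarrow(\ext^3N)_Q\longrightarrow H_4(\cX_i,\cB)\stackrel{\sigma_i}{\longrightarrow}\Sigma_i\longrightarrow0, \]
where the first map sends a class in $\ext^3N=H_3(BN)$ to its cone.
\item The image of $H_5(\cX_i,\cB)\to H_4(\cB)$ is contained in that of $H_4(\cB'_i)$.
\item The map $\cB_i'\cup\mathrm{Cone}(BN)\to\cX_i$ is zero on $H_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Serre spectral sequence of $(\cX_i,\cB)\to(\cT_i,BQ)$. The homology of $K(P,2)$ is $\Gamma^kP$ in degree $2k$, and zero in odd degrees. The module $\Gamma^kP$ has a basis indexed by the multisets of size $k$ in $Q$. Since $Q$ is torsion-free, it is a free $\Z Q$-module for $k\geq1$. Hence the only nonzero terms are
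\[ E^2_{2k,q}=(\Gamma^kP\otimes\ext^qN)_Q,\qquad k\geq1. \]
They are quotients of the corresponding terms for the principal torus bundle over $K(P,2)$. So by (X2), the differential $d^2$ is induced, up to sign, by the Koszul differential $\Gamma^kP\otimes\ext^qN\to\Gamma^{k-1}P\otimes\ext^{q+1}N$ associated with $\partial_i$.

(1) The inclusion $\Gamma^2P\subset P\otimes P$ identifies $E^2_{4,0}$ with $\{s\in\Z Q\mid\bar s=s\}$, and the edge map with $\sigma_i$. The differential to $E^2_{2,1}=N$ is $\pm\partial_i$. So $E^\infty_{4,0}=\Sigma_i$.

Since $P\cong J\oplus N$ as abelian groups, the Koszul sequence
\[ \Gamma^2P\otimes N\to P\otimes\ext^2N\to\ext^3N\to0 \]
is exact. Taking coinvariants gives $\ker\sigma_i=E^\infty_{2,2}=(\ext^3N)_Q$.

To identify the first map, we work over the fiber $K(P,2)$, where the total space is a $K(J,2)$. The same computation shows that the kernel of $H_4(K(J,2),BN)\to\Gamma^2P$ is $\ext^3N$. The class of $p\otimes(a\wedge b)$ is represented by a product $D^2\times T^2$ with boundary $\pm\partial_i(p)\wedge a\wedge b$. So the boundary map identifies this kernel with $H_3(BN)$. The cones lie in this kernel, because cup products vanish in the suspension $\mathrm{Cone}(BN)/BN$. This proves (1).

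(2) Restrict all spaces to the $1$-skeleton of $BQ$. In the new spectral sequence, the columns $p\le1$ still vanish, and the columns $p=2$ and $p=4$ of $E^2$ are unchanged. Hence the new terms $E^\infty_{4,1}$ and $E^\infty_{2,3}$ map onto the old ones. These are the only contributions to $H_5(\cX_i,\cB)$. So every class in this group comes from the part lying over the $1$-skeleton.

(3) The source is homotopy equivalent to a wedge of circles and of copies of the suspension of $BN$. Each such suspension lifts to the universal cover $K(J,2)$ of $\cX_i$. The group $H_4(K(J,2))=\Gamma^2J$ is detected by cup products, and these vanish in a suspension.
\end{proof}

\subsection{Proof of Theorem \ref{th:exact}}

By Lemma \ref{lem:adapted}, $\sigma_i(\Theta(L,\rho))$ is the equivariant self-intersection number of the lift $\tilde f_i$. This is $e+\sum_p\varepsilon(p)(g_p+g_p^{-1})$, where $e$ is the normal Euler number. Its augmentation is a self-intersection number in $S^4$, hence is zero. So it equals $\sigma_i(L,\rho)$.

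Let $D_i'$ be the part of degree at most $4$ of the subcomplex $\{q\geq3\}$ of $C^i$. It consists of all $3$-chains of $BN_i$ and all $4$-chains of $\cB'_i$. By Lemma \ref{lem:wall},
\[ H_3(D_i')=H_3(D_i)=(\ext^3N_i)_{Q_i}, \]
and $H_4(D_i')$ maps onto both $H_4(D_i)$ and $H_4(\cB_i')$. By Lemma \ref{lem:cone}, the mapping cone of $\bigoplus D_i'\to C_*(\cB)$ therefore computes $H_k(\bC_n)$ for $k\le4$.

The map $D_i'\to C_*(\cX_i)$ has a null-homotopy $h$. In degree $3$, let $h$ be the cone. For a basis element $y$ of degree $4$, the cycle $y-h(\partial y)$ bounds in $\cX_i$ by Lemma \ref{lem:rel}(3), and we let $h(y)$ be a chain that it bounds. These null-homotopies give a chain map from the mapping cone to $C_*(\cX)$. We obtain a commutative diagram with exact rows:
\[
\begin{array}{ccccccccc}
\bigoplus H_4(D_i')&\to&H_4(G)&\to&H_4(\bC_n)&\to&\bigoplus H_3(D_i')&\to&H_3(G)\\
\downarrow&&\|&&\downarrow&&\downarrow&&\|\\
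\bigoplus H_5(\cX_i,\cB)&\to&H_4(G)&\to&\cL_n&\to&\bigoplus H_4(\cX_i,\cB)&\to&H_3(G).
\end{array}
\]
By Lemma \ref{lem:rel}(2), the two leftmost horizontal maps have the same image. By Lemma \ref{lem:rel}(1), the fourth vertical map is injective with cokernel $\bigoplus\Sigma_i$. It follows that $H_4(\bC_n)$ maps isomorphically onto $\ker\sigma$.

The last map of the top row has cokernel $H_3(\bC_n)$, since $H_2(D_i')=0$. The last map of the bottom row is onto, since $H_3(\cX)=0$. So the latter induces a surjection $\bigoplus\Sigma_i\to H_3(\bC_n)$, whose kernel is the image of $\sigma$.\qed

\section{Computations}\label{sec:comp}

We now prove Theorem \ref{th:values}. By \eqref{eq:gr}, we need the groups $H_*(\fg_n)_d$ when all entries of $d$ are at most $2$. \emph{All degrees in this section are of this form.} If all entries are at most $1$, the Koszul complex agrees with that of the free Lie ring, and there is no homology beyond $H_1$. We denote by $h_k(d)$ the rank of $H_k(\fg_n)_d$.

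\subsection{Two and three components}\label{sec:three}

Let $x,y,z$ be the generators of $\fg_3$, and set
\[ a=[y,z],\quad b=[z,x],\quad c=[x,y],\quad w_x=[x,a],\quad w_y=[y,b],\quad w_z=[z,c]. \]
The last three elements are central and sum to zero. Our convention for the Koszul differential is
\[ \partial(g_1\wedge\dots\wedge g_k)=\sum_{i<j}(-1)^{i+j+1}[g_i,g_j]\wedge g_1\wedge\cdots\widehat{g_i}\cdots\widehat{g_j}\cdots\wedge g_k. \]
Up to permutation, the degrees with an entry equal to $2$ are as follows.

\begin{itemize}
\item In degree $(2,0,0)$ the complex is zero. In degrees $(2,1,0)$ and $(2,2,0)$ it is spanned by the cycle $x\wedge c$ and the cycle $x\wedge y\wedge c$, respectively.
\item In degree $(1,1,2)$, the groups $\ext^3$ and $\ext^2$ have ranks $2$ and $3$, with
\[ \partial(y\wedge z\wedge b)=a\wedge b+z\wedge w_y,\qquad\partial(x\wedge z\wedge a)=a\wedge b+z\wedge w_x. \]
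The homology is $H_2=\Z$, generated by $a\wedge b=-z\wedge w_y$.
\item In degree $(1,2,2)$, the groups $\ext^4,\ext^3,\ext^2$ have ranks $1,4,2$, and $\ext^3\to\ext^2$ is onto. A basis of $3$-cycles is
\[ \eta_x=y\wedge a\wedge b-y\wedge z\wedge w_y,\qquad\eta_x'=z\wedge a\wedge c-y\wedge z\wedge w_z, \]
and $\partial(x\wedge y\wedge z\wedge a)=\eta_x+\eta_x'$. The homology is $H_3=\Z\eta_x$.
\item In degree $(2,2,2)$, the groups $\ext^4,\ext^3,\ext^2$ have ranks $5,7,1$, and $H_2=0$ by Lemma \ref{lem:vanish}. The differential on $\ext^4$ is given by
\begin{align*}
\partial(x\wedge y\wedge z\wedge w)&=-(x\wedge a+y\wedge b+z\wedge c)\wedge w\qquad(w=w_y,w_z),\\
\partial(x\wedge y\wedge a\wedge b)&=a\wedge b\wedge c-y\wedge b\wedge w_x-x\wedge a\wedge w_y,
\end{align*}
and the two cyclic permutations of the second line. Use the three displayed boundaries to eliminate $z\wedge c\wedge w$ and $a\wedge b\wedge c$. The other two become
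\[ 2(x\wedge a\wedge w_y-y\wedge b\wedge w_z)\quad\text{and}\quad2(y\wedge b\wedge w_x-x\wedge a\wedge w_z). \]
So $H_4=0$ and $H_3\cong\Z\oplus(\Z/2)^2$.
\end{itemize}

In particular $H_4(\bC_n)=0$ for $n\le3$. Next consider the subcomplex of $\bC_n$ spanned by the weights with at least two entries equal to $2$. Its graded pieces have homology only in degree $3$, and the quotient has no homology in degrees at least $3$. For $n=2$, we get $H_3(\bC_2)=\Z$. For $n=3$, we get an extension of $\Z^6$ by $\Z\oplus(\Z/2)^2$, so that $H_3(\bC_3)\cong\Z^7\oplus(\Z/2)^2$.

\subsection{Rational homology}

Let $\chi(a,k)=\sum_j(-1)^jh_j(d)$, where $d$ has $a$ entries equal to $2$, $k$ entries equal to $1$, and all other entries zero. The ring $\Lambda_i$ has rank $s!$ in each multilinear degree that involves $s$ variables. If $A(t)$ is its Hilbert series, that of $\ext^2\Lambda_i$ is $\frac12(A(t)^2-A(t^2))$. So \eqref{eq:split}, with $d_i=1$ and $d_i=2$, gives
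\begin{align*}
\chi(a,k+1)&=-\sum_{j,l}\binom aj\binom kl(j+l)!\;\chi(a-j,k-l+j),\\
2\chi(a+1,0)&=-\sum_j\binom ajj!\,\big(\chi(a-j,j+1)+\chi(a-j,0)\big).
\end{align*}
Starting from $\chi(0,0)=1$, we obtain the following values.
\begin{equation}\label{eq:table}
\begin{array}{c|rrrrrr}
a\backslash k&0&1&2&3&4&5\\\hline
0&1&-1&0&0&0&0\\
1&0&1&1&3&12\\
2&-1&-1&-4&-18\\
3&-1&-2&-15\\
4&-3&-13\\
5&-2
\end{array}
\end{equation}

Now suppose that $d=(d',2)$, and work over $\Q$. Set $\fq=\fg_{n-1}\otimes\Q$, $U=U(\fq)$ and $A=\Lambda_n\otimes\Q$. The kernel $\fJ$ of $U\to A$ is spanned by the homogeneous elements that have degree at least $2$ in some generator. Let $u\mapsto\bar u$ be the antipode of $U$, and let $U^+$ be its fixed subspace.

\begin{lemma}\label{lem:rat}
If at most one entry of $d'$ equals $2$, then $h_4(d)=0$. If at least one entry of $d'$ equals $2$, then $H_3(\fg_n)_d\otimes\Q$ is the part of degree $d'$ of
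\[ U^+\big/\mathrm{span}\{\bar uv+\bar vu\mid u,v\in\fJ\}. \]
\end{lemma}

\begin{proof}
In the Koszul exact sequence
\[ 0\to S^2\fJ\to S^2U\to U\otimes A\to\ext^2A\to0, \]
the two middle terms are projective $U$-modules, with coinvariants $U^+$ and $A$. By \eqref{eq:split}, the groups $H_4$ and $H_3$ are thus the homology groups, at the first and second terms, of
\[ (S^2\fJ)_\fq\to U^+\to A,\qquad\text{where }u\cdot v\mapsto\bar uv+\bar vu. \]
In degree $d'$, the first term vanishes under the first hypothesis, and the last term vanishes under the second.
\end{proof}

\subsection{Four components}

We keep the notation of Section \ref{sec:three}, and denote by $X,Y,Z$ the variables of $\Lambda_4$. After a permutation, we may assume that $d=(d',2)$.

\begin{lemma}\label{lem:tors}
We have $H_k(\fg_4)_d=0$ for $k\geq5$. The torsion subgroup of $H_4(\fg_4)_d$ is $(\Z/2)^3$ if $d=(2,2,2,2)$, and is trivial otherwise.
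\end{lemma}

\begin{proof}
Let $M=\ext^2\Lambda_4$. By \eqref{eq:split}, we must study the complex $\bigoplus_e(\ext\fg_3)_e\otimes M_{d'-e}$, with a shift of homological degree by $2$. Since $M_0=0$, the degree $e=(2,2,2)$ does not occur. In all other degrees $H_*(\fg_3)_e$ is free abelian, so $(\ext\fg_3)_e$ contracts onto its homology. Filter by the degree in $M$. By the homological perturbation lemma, our complex is homotopy equivalent to one with terms
\[ \mathsf M_j=\bigoplus\nolimits_eH_j(\fg_3)_e\otimes M_{d'-e}. \]
The part of its differential that raises the degree in $M$ by one is
\[ \eta\otimes\mu\mapsto\pm\sum\nolimits_{s\in\{x,y,z\}}\iota_s\eta\otimes s\mu, \]
where $\iota_s$ is contraction with the linear form dual to $s$. By Section \ref{sec:three}, $\mathsf M_j=0$ for $j\geq4$. It remains to show that $\mathsf M_3\to\mathsf M_2$ is injective, and to find the torsion of its cokernel.

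The module $M$ is zero in degree $(0,0,2)$, and is spanned by $1\wedge Z$ in degree $(0,0,1)$. So $\mathsf M_3=0$ unless $d'$ is, up to permutation, $(2,2,1)$ or $(2,2,2)$.

If $d'=(2,2,1)$, then $\mathsf M_3$ is generated by $(x\wedge y\wedge c)\otimes(1\wedge Z)$. Its boundary has the primitive component $\pm(y\wedge c)\otimes(X\wedge Z+1\wedge XZ)$. So the map is split injective.

If $d'=(2,2,2)$, set $\mu=1\wedge X$. A basis of $\mathsf M_3$ is given by $\eta_x\otimes\mu$ and its two cyclic permutations. In homology,
\[ \iota_y\eta_x=a\wedge b-z\wedge w_y=2\,a\wedge b, \]
and $y\mu=Y\wedge X+1\wedge YX$. So the coefficient of $(a\wedge b)\otimes(1\wedge YX)$ is $\pm2$ in the boundary of $\eta_x\otimes\mu$. It is zero in the boundaries of the other two basis elements. By cyclic symmetry, the matrix of $\mathsf M_3\to\mathsf M_2$ has a diagonal $3\times3$ submatrix with diagonal entries $\pm2$.

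We claim that this whole matrix is even. Modulo $2$, we have $x\mu=0$, and $y^2$ and $z^2$ act trivially on $M$. Consider the chain
\[ \Xi=\eta_x\otimes\mu+(y\wedge z\wedge b)\otimes y\mu+(x\wedge y\wedge a+y\wedge z\wedge c)\otimes z\mu+(x\wedge y\wedge z)\otimes yz\mu. \]
In $\partial\Xi$ modulo $2$, the terms in $a\wedge b$, $z\wedge w_y$, $y\wedge w_y$, $x\wedge a$ and $z\wedge c$ cancel in pairs. The terms in $z\wedge b$, $y\wedge c$ and $x\wedge z$ have coefficients $y^2\mu$, $z^2\mu$ and $y^2z\mu$. The remaining coefficients are
\begin{align*}
y\wedge b&:\ (a+zy+yz)\mu=0,& y\wedge a&:\ (b+xz)\mu=zx\mu,\\
x\wedge y&:\ (az+zyz)\mu=yz^2\mu,& y\wedge z&:\ (w_y+by+cz+xyz)\mu=yzx\mu.
\end{align*}
All of these vanish. So $\Xi$ is a cycle modulo $2$, with leading term $\eta_x\otimes\mu$. Its cyclic permutations have independent leading terms and $\mathsf M_4=0$, so the third homology modulo $2$ has dimension $3$. This proves the claim.

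Thus $\mathsf M_3\to\mathsf M_2$ is twice a split injection, and the torsion of its cokernel is $(\Z/2)^3$.
\end{proof}

\begin{lemma}\label{lem:rank}
For $n=4$, we have $h_4(d)=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:rat} and Section \ref{sec:three}, only $d'=(2,2,1)$ and $d'=(2,2,2)$ remain. By Lemmas \ref{lem:vanish} and \ref{lem:tors}, the Euler characteristic is $h_4(d)-h_3(d)$. By \eqref{eq:table}, it is then enough to show that $h_3(d)$ is at most $2$ and $3$, respectively. These numbers are the dimensions of $(S^2\fq)_{d'}$.

Identify $U$ with the symmetric algebra of $\fq$ by symmetrization. Then $U^+$ is spanned by the monomials with an even number of factors. Let $u,v\in\fJ$ be monomials. If their numbers of factors have the same parity, the leading term of $\bar uv+\bar vu$ is $\pm2uv$. Otherwise $\bar uv+\bar vu=\pm[u,v]$, and its leading term is the Poisson bracket $\pm\{u,v\}$, when this is nonzero. By Lemma \ref{lem:rat}, it suffices to check that these leading terms span all monomials with four or six factors.

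In degree $(2,2,1)$, these monomials are $x^2\cdot ya$, $y^2\cdot xb$ and $xyzc$. The first two are products of two elements of $\fJ$, and
\[ \{x^2,y^2z\}=4xyzc-2xy^2b. \]
In degree $(2,2,2)$ they are, up to cyclic permutation, $x^2\cdot y^2z^2$, $x^2\cdot a^2$, $xb\cdot ya$ and $xyzw_z$. The first three are products of two elements of $\fJ$, and
\[ \{xc,yz^2\}=z^2c^2-2yzbc+2xyzw_z.\qedhere \]
\end{proof}

The weight $(2,2,2,2)$ spans a subcomplex of $\bC_4$. By Lemmas \ref{lem:tors} and \ref{lem:rank}, its fourth homology is $(\Z/2)^3$, and the quotient has no homology in degrees at least $4$. Hence $H_4(\bC_4)\cong(\Z/2)^3$.

\subsection{Five or more components}

Let $n=5$ and $d=(2,2,2,2,2)$. We have just seen that the rational homology of $\fg_4$ vanishes beyond $H_3$, in all the degrees that we consider. Filter the coefficients in \eqref{eq:split} by degree. This shows that $h_k(d)=0$ for $k\geq6$, and that $h_5(e)=0$ for all $e\neq d$, since such an $e$ has an entry at most $1$. The second fact implies that the rank of $H_4(\bC_5)$ is at least $h_4(d)$. The first, with Lemma \ref{lem:vanish} and \eqref{eq:table}, gives
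\[ h_4(d)=h_3(d)+h_5(d)-2. \]

It remains to show that $h_3(d)\geq12$, for which we use Lemma \ref{lem:rat}. Let $\Delta:U\to A\otimes A$ be the algebra map given by $\xi_j\mapsto X_j\otimes1+1\otimes X_j$. For a word $w$ in which each of $X_1,\dots,X_4$ occurs once, let $w^*$ be the reversed word, and let $\ell_w(u)$ be the coefficient of $w\otimes w^*$ in $\Delta(u)$.

Let $u,v\in\fJ$ be homogeneous, with $uv$ of degree $(2,2,2,2)$. Then $u$ has degree $2$ in some $\xi_j$, and $v$ has degree $2$ in some $\xi_k$ with $k\neq j$. In every monomial of $\Delta(uv)$, the variable $X_j$ precedes $X_k$ in both tensor factors. So $\ell_w(uv)=0$, and $\ell_w$ defines a linear form on $H_3(\fg_5)_d\otimes\Q$.

Now consider the central elements $\lambda=[[[\xi_1,\xi_2],\xi_3],\xi_4]$ and $\lambda'=[[[\xi_4,\xi_3],\xi_2],\xi_1]$. We have $\lambda\lambda'\in U^+$ and $\Delta(\lambda\lambda')=\lambda\otimes\lambda'+\lambda'\otimes\lambda$. In $A$, both elements change sign under reversal of words, and their only common monomials are $X_1X_2X_3X_4$ and its reverse. So $\ell_w(\lambda\lambda')=2$ for these two words, and $\ell_w(\lambda\lambda')=0$ for all others. Permuting the generators, we obtain $4!/2=12$ independent classes. Thus $H_4(\bC_5)$ has rank at least $10$.

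Finally, let $n>5$. The inclusion $\mathrm RF_5\to\mathrm RF_n$ and the projection $\mathrm RF_n\to\mathrm RF_5$ extend to the crossed modules, the projection sending $P_i$ to $0$ for $i>5$. They exhibit $\cL_5$ as a retract of $\cL_n$, compatibly with $\sigma$. By Theorem \ref{th:exact}, $H_4(\bC_5)$ therefore injects into $H_4(\bC_n)$. This completes the proof of Theorem \ref{th:values}.\qed

\section{Closing remarks}

\subsection{The two-component case}

For $n=2$ we have $Q_i=\langle t\rangle$ and $\Sigma_i=z\Z[z]$, where $z=2-t-t^{-1}$. The group $\cA_2$ acts trivially on the $\Sigma_i$, hence on $\cL_2$. So $\cL_2$ is the set of link-homotopy classes, and Theorem \ref{th:exact} reads
\[ 0\longrightarrow\cL_2\longrightarrow z\Z[z]\oplus z\Z[z]\longrightarrow\Z\longrightarrow0. \]
This is the exact sequence of \cite[Thm.~1.3]{ST}.

\subsection{Link maps with vanishing Kirk invariants}

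The link maps of Corollary \ref{cor:main}(2) and (3) are detected neither by the invariants of \cite{AMY,Stirling} nor, by \cite[Thm.~1.2]{Jab}, by the quandle singularity invariants of \cite{Marcic}. By Corollary \ref{cor:main}(1), all their $3$-component sub-link maps are link-homotopically trivial. By \cite{BT}, they are not link-homotopic to embeddings.

These examples are obtained by transversality, and we do not give cross-section pictures of them. For $n\geq5$, the kernel of $\sigma$ is the homology of the finite complex $\bC_n$, but we have only bounded its rank from below. It would be interesting to compute it in closed form, and to find a formula for $\Theta$ in terms of the cut-diagrams of \cite{AMY}.

\end{document}
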